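\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pf}{\partial^{\flat}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Finite-time blow-up for the forced semi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

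\begin{abstract}
We construct smooth solutions of the 2D periodic semi-geostrophic (SG) equations that start from rest and blow up in finite time, under a force that stays bounded in $C^{1,\mu}$. The exponent $\mu<1$ is arbitrary. The potential vorticity remains between two positive constants but loses continuity at a point, and the gradient of the geostrophic wind becomes unbounded. For small $\mu$ the potential vorticity can be kept arbitrarily close to a constant. No force of this class can make a smooth solution of the 2D Euler equations singular, so the global regularity theorem for Euler does not extend to its fully nonlinear counterpart. We also prove blow-up for the forced 3D compressible SG equations, at any prescribed interior point of an atmosphere at rest. The proof uses corner solutions of a two-phase Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

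The semi-geostrophic (SG) equations describe rotation-dominated flows of the atmosphere, and they owe much of their interest to their ability to produce sharp gradients. Global weak solutions exist for both the incompressible system \cite{BB} and the compressible system \cite{CM,BELP}. Smooth solutions are known to exist for a short time \cite{Loeper}. Whether they can break down without the help of a boundary is a basic open question.

The simplest setting for this question is the torus $\T^2=\R^2/\mathbb Z^2$. In \emph{geostrophic variables}, and with an external force $v$, the equations are
\begin{equation}\label{eq:SG}
\partial_t\rho+\nabla\cdot\big(\rho\,(\W+v)\big)=0,\qquad \W=J(y-\nabla\phi),\qquad \det D^2\phi=\rho .
\end{equation}
Here $J(a_1,a_2)=(-a_2,a_1)$, the potential $\phi(t,\cdot)$ is convex, and $\phi-|y|^2/2$ is periodic. As in \cite{BELP}, we call $\rho$ the \emph{potential vorticity} and $\W$ the \emph{geostrophic wind}. The state of rest is $\rho=1$. If the determinant is linearised at this state, then \eqref{eq:SG} becomes the vorticity form of the 2D Euler equations. Their solutions stay regular for all time, for every force in $L^\infty_tC^{1,\mu}_y$ with $\mu>0$.

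The purpose of this paper is to show that the corresponding statement for \eqref{eq:SG} is false for every $\mu<1$, and that the same singularity occurs in the 3D compressible system.

\subsection{Summary of results}

Our first theorem concerns the periodic problem.

\begin{thm}[Blow-up on the torus]\label{thm:torus}
Let $\mu\in(0,1)$ and $\tau>0$. There exist a smooth force $v:[0,\tau)\times\T^2\to\R^2$ with
\[
\sup_{0\le t<\tau}\|v(t)\|_{C^{1,\mu}(\T^2)}<\infty
\]
and a smooth solution $(\rho,\phi)$ of \eqref{eq:SG} on $[0,\tau)$ with $\rho(0)=1$, such that the following hold.
\begin{enumerate}[(i)]
\item There is a constant $C$ such that $1/C\le\rho\le C$.
\item $\|D^2\phi(t)\|_{L^\infty}\ge e^{\mu/(\tau-t)}$ for all $t$ close to $\tau$.
\item As $t\to\tau$, $\rho(t)$ converges in $C^\infty_{\mathrm{loc}}(\T^2\setminus\{0\})$ to a function that has no limit at $0$.
\item Every bounded weak solution with the same force and initial data equals $\rho$ on $[0,\tau)$.
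\end{enumerate}
Moreover, for each $\eps_0>0$ there exists $\mu_0>0$ such that, if $\mu<\mu_0$, the solution can be chosen with $|\rho-1|\le\eps_0$ on $[0,\tau)\times\T^2$.
\end{thm}

Adding $y_3^2/2$ to $\phi$ gives a solution of the 3D incompressible SG equations on $\T^3$ that blows up in the same way.

Next we recall the compressible system from \cite{CM,BELP}, in units where the Coriolis parameter is $1$. Let $\X\subset\R^3$ be the fluid domain and $\Y\supset\X$ the geostrophic domain (see Section \ref{sec:notation}). Let $\mathcal T_c$ be the optimal transport cost for
\[
c(x,y)=\frac1{y_3}\Big(\frac12|x_h-y_h|^2+gx_3\Big),\qquad x_h=(x_1,x_2),
\]
where $g>0$. Let $f(\sigma)=\kappa\sigma^\gamma$ for $\sigma\ge0$ and $f=+\infty$ otherwise, where $\kappa>0$ and $\gamma\in(1,2)$. For a compactly supported probability measure $\alpha$ on $\Y$, the energy
\[
E(\sigma,\alpha)=\mathcal T_c(\sigma,\alpha)+\int_\X f(\sigma)\dd x
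\]
has a unique minimiser $\sigma_*[\alpha]$ among probability densities on $\X$, and there is a unique optimal map $T_\alpha$ from $\sigma_*[\alpha]$ to $\alpha$ \cite[Section 2.2]{BELP}. With $J(a_1,a_2,a_3)=(-a_2,a_1,0)$, the forced compressible SG equations are
\begin{equation}\label{eq:CSG}
\partial_t\alpha+\nabla\cdot\big(\alpha\,(\W[\alpha]+v)\big)=0,\qquad \W[\alpha](y)=J\big(y-T_\alpha^{-1}(y)\big).
\end{equation}
The atmosphere at rest \cite[Proposition 6.1]{BELP} is
\[
\overline\alpha=\sigma_\ell\,\mathbf 1_\X,\qquad \sigma_\ell(y)=(f^*)'(\ell-g\ln y_3),
\]
where $f^*$ is the Legendre transform of $f$ and $\ell$ is chosen so that the total mass is $1$.

\begin{thm}[Blow-up in a compressible atmosphere]\label{thm:compressible}
Let $0<\mu<(\sqrt5-1)/2$ and $\tau>0$. Let $B$ be an open ball, centred at $y_*$, whose closure lies in $\operatorname{int}\X\cap\{\sigma_\ell>0\}$. There exist a smooth force $v:[0,\tau)\times\Y\to\R^3$, supported in $\overline B$ and bounded in $C^{1,\mu}$ uniformly in time, and a solution $\alpha$ of \eqref{eq:CSG} on $[0,\tau)$ with $\alpha(0)=\overline\alpha$, such that the following hold.
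\begin{enumerate}[(i)]
\item $\alpha-\overline\alpha$ and $T_\alpha^{-1}-\mathrm{id}$ are smooth and supported in $B$, and $1/C\le\alpha\le C$ in $B$.
\item $\|\nabla\W[\alpha(t)]\|_{L^\infty(B)}\ge e^{\mu/(\tau-t)}$ for all $t$ close to $\tau$.
\item As $t\to\tau$, $\alpha(t)$ converges locally uniformly in $B\setminus\{y_*\}$ to a function that has no limit at $y_*$.
\end{enumerate}
\end{thm}

The singularity comes from a feedback loop with two parts. Suppose first that $\rho$ jumps across a curve shaped like $y_1=|y_2|^\lambda$, $\lambda\in(1,2)$, rounded off for $|y_2|\le H$. Such a curve is uniformly of class $C^{1,\lambda-1}$, so for the Poisson equation the velocity would be uniformly Lipschitz. For the Monge--Amp\`ere equation and a suitable jump we find instead that $\partial_1^2\phi\simeq H^{1-\lambda}$ at the tip. Secondly, a shear of this size combines with a transverse force gradient of size $a$ to stretch the fluid at the rate $(aH^{1-\lambda})^{1/2}$. So a force whose gradient tends to zero almost as fast as $H^{\lambda-1}$ can still thin the transition layer of a smooth $\rho$ at a non-integrable rate. The layer then behaves like a jump down to smaller scales, $H$ can decrease, and the shear grows further.

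We emphasise what is not proved. The unforced problem remains open, and so does the problem with a force that is smooth up to the blow-up time. The regularity of $v$ is measured in geostrophic variables, as in the local theory \cite{Loeper}. Our force is not divergence-free, so potential vorticity is not exactly conserved. However, $\nabla\cdot v$ is bounded in $C^{0,\mu}$, and in Theorem \ref{thm:torus} it tends to zero at the singular point; see Remark \ref{rmk:div}.

\subsection{Background}

Geostrophic variables were introduced by Hoskins \cite{Hoskins}. A parcel with physical position $x$ and geostrophic position $y$ obeys $\dot y=J(y-x)+v(t,y)$. The horizontal part of $v$ is a body force, turned through a right angle, and its vertical part is a heat source. In \eqref{eq:SG} we have $x=\nabla\phi(y)$. Since $\det D^2\phi$ is bounded, Theorem \ref{thm:torus} implies that the gradient of the geostrophic wind also blows up in physical variables.

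In the classical models of Hoskins and Bretherton \cite{HB}, singularities form at a rigid boundary. Cullen and Purser \cite{CP} continued these solutions as fronts that penetrate the fluid. The singularity found here is of a different kind. It is an isolated interior point, the wind remains continuous there, and it is the potential vorticity that becomes discontinuous.

\subsection{Previous results}

Global weak solutions in geostrophic variables were obtained by Benamou and Brenier \cite{BB}, and in the compressible case by Cullen and Maroofi \cite{CM}. Bourne, Egan, Lavier and Pelloni \cite{BELP} extended the latter result to all compactly supported measures. Weak solutions in physical variables were constructed in \cite{ACDF}; see \cite{Figalli} for a survey, and \cite{Le,CGLWZ} for H\"older estimates on $\partial_t\phi$.

Loeper \cite{Loeper} proved local existence on the torus for Dini continuous data, and uniqueness for H\"older continuous data. Local existence with a variable Coriolis parameter is due to Cheng, Cullen and Feldman \cite{CCF}. Lower bounds on the lifespan near rest appear in \cite{Loeper,Armegioiu}. Mooney and Sen \cite{MS} showed that rotating waves of the unforced 2D system with density bounded above and below have $C^{1,1}$ potentials, which is better than what holds for steady Euler flows. In the other direction, Wang \cite{Wang} gave quasi-homogeneous solutions of the Monge--Amp\`ere equation with bounded positive density and unbounded Hessian, and Figalli, Jhaveri and Mooney \cite{FJM} showed that the Schauder estimates for this equation are superlinear. Those results are static, and do not say whether transport can create such densities from smooth ones. We know of no earlier example of blow-up for \eqref{eq:SG} with a force in $L^\infty_tC^{1,\mu}_y$.

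The idea of seeking blow-up under a force that stays in a well-posedness class is taken from C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, who treated the 3D Euler equations with a force in $C^{1,\mu}$, $\mu<1/2$; see also \cite{CLM}. Stronger results for that equation have since appeared \cite{ABC,Zheng}. Those constructions make the vorticity unbounded, which cannot happen to $\rho$, and our mechanism is different. Our corner solution has the scaling of Wang's examples. We obtain it from the partial Legendre transform (see, e.g., \cite{DS}), under which it becomes an interface corner of the type studied by Kellogg \cite{Kellogg}. The degree argument in Section \ref{sec:twophase} is in the spirit of the work of Alessandrini and Nesi \cite{AN} on $\sigma$-harmonic maps.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes notation and reduces the construction of the force to a local problem. In Section \ref{sec:twophase} we solve the two-phase Monge--Amp\`ere equation. In Section \ref{sec:local} we replace the interface by a thin layer and estimate the force. Theorems \ref{thm:torus} and \ref{thm:compressible} are proved in Sections \ref{sec:torus} and \ref{sec:compressible}. Appendix \ref{sec:app} contains two calculus lemmas.

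\section{Preliminaries}\label{sec:prelim}

\subsection{Assumptions and notation}\label{sec:notation}

\begin{itemize}
\item $\Y=\R^2\times I$, where $I$ is an open interval with compact closure in $(0,\infty)$. The set $\X\subset\Y$ is nonempty, compact, connected, and the closure of its interior.
\item $B_r$ is the open disc of radius $r$ centred at $0$. For scalar functions, the subscripts $t,1,2,\xi,z$ denote partial derivatives. We write $a\simeq b$ if $a/b$ lies between two positive constants.
\item We fix $\lambda\in(1,2)$ and $0<\mu<\lambda-1$, and set
\begin{equation}\label{eq:exponents}
M=\frac{\lambda}{2-\lambda},\qquad \nu=M-\lambda=(\lambda-1)M .
\end{equation}
\item In the construction the blow-up time is $0$. For $t\in[-1,0)$ we set
\[
s=\frac1{|t|},\qquad H=e^{-s},\qquad \eps(t)=\frac{t^2}{M},\qquad\text{so that}\qquad \frac{\mathrm dt}{\eps(t)}=M\dd s .
\]
\item Distance to the singular point is measured by
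\[
d=H+|y_1|^{1/\lambda}+|y_2|,\qquad d_0=H+|y_2| .
\]
We write $a\lessapprox d^m$ if, for every $\eta>0$, we have $|a|\le C_\eta d^{m-\eta}$ uniformly for $t\in[-1,0)$ and $y$ in bounded sets. The same notation is used with other weights in place of $d$.
\end{itemize}

\begin{defn}[Symbol classes]
A smooth function $a(t,y_1,y_2)$ belongs to $S^m$ on a given region if
\[
\partial_t^i\partial_1^j\partial_2^ka\lessapprox d^{\,m-\lambda j-k}\qquad\text{for all }i,j,k\ge0 .
\]
A smooth function $a(t,\theta,y_2)$, defined for $\theta\in[-1,0]$, belongs to $L^m$ if
\[
\partial_t^i\partial_\theta^j\partial_2^ka\lessapprox d_0^{\,m-k}\qquad\text{for all }i,j,k\ge0 .
\]
This includes functions of $(t,y_2)$ alone. (The letter $L$ stands for \emph{layer}. The only Lebesgue spaces that we use are $L^2$ and $L^\infty$.)
\end{defn}

The classes grow as $m$ decreases, and orders add under multiplication. If $a\in S^m$ and $a\ge d^m/C$, then $1/a\in S^{-m}$, and likewise for $L^m$.

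\subsection{The forced SG equations}

\begin{defn}[Bounded weak solution]
A \emph{bounded weak solution} of \eqref{eq:SG} is a bounded probability density $\rho$, weakly continuous in time, that satisfies the continuity equation in the sense of distributions, where $\phi$ solves the Monge--Amp\`ere equation in the sense of Alexandrov.
\end{defn}

Weak--strong uniqueness is known for the unforced equations \cite{FT}. The version that we need has a short proof.

\begin{lemma}[Weak--strong uniqueness]\label{lem:unique}
Let $v$ be smooth on $[0,t_1]\times\T^2$ and let $(\rho,\phi)$ be a smooth solution of \eqref{eq:SG} there, with $\rho>0$. Then every bounded weak solution $(\rho',\phi')$ with $\rho'(0)=\rho(0)$ satisfies $\rho'=\rho$.
\end{lemma}

\begin{proof}
Let $r=\rho'-\rho$ and $\psi=\phi'-\phi$, normalised to have mean zero. If $\phi'$ is smooth, then $r=\frac12\nabla\cdot(\operatorname{cof}(D^2\phi+D^2\phi')\nabla\psi)$. Since $\phi$ is uniformly convex and $\phi'$ is convex,
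\[
\|\nabla\psi\|_{L^2}^2\le -C\int r\psi\dd y,
\]
where $C$ depends only on $\phi$. This inequality extends to general $\phi'$ by mollification and the weak continuity of Monge--Amp\`ere measures. Hence $\|\nabla\psi\|_{L^2}\le C\|r\|_{L^2}$.

The field $u'=J(y-\nabla\phi')+v$ is bounded in $BV\cap L^\infty$ and has bounded divergence, and $\partial_tr+\nabla\cdot(ru')=J\nabla\psi\cdot\nabla\rho$. Bounded solutions of such an equation are renormalised \cite{Ambrosio}. Therefore $\frac{\mathrm d}{\mathrm dt}\|r\|_{L^2}^2\le C\|r\|_{L^2}^2$, and $r=0$.
\end{proof}

\begin{rmk}[Comparison with the Euler equations]
Replace the Monge--Amp\`ere equation in \eqref{eq:SG} by its linearisation $\Delta\phi=\rho+1$, and let $v\in L^\infty(0,\tau;C^{1,\mu})$. Integration along characteristics gives
\[
\|\rho(t)\|_{L^\infty}\le C,\qquad \|\rho(t)\|_{C^{0,\mu}}\le C\exp\Big(\int_0^t\|D^2\phi\|_{L^\infty}\dd t'\Big).
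\]
Potential theory gives $\|D^2\phi\|_{L^\infty}\le C\log(2+\|\rho\|_{C^{0,\mu}})$; see \cite[Chapter 4]{MB}. By Gr\"onwall's inequality both norms stay bounded up to time $\tau$. So Theorem \ref{thm:torus} is an effect of the nonlinearity of the determinant.
\end{rmk}

The next lemma shows that it is enough to find the force near the singular point.

\begin{lemma}[Completion of a local force]\label{lem:completion}
Let $B\subset\R^n$, $n\ge2$, be an open ball centred at $y_*$. Let $\alpha>0$ and $\W$ be smooth on $[t_0,0)\times\overline B$. Assume the following:
\begin{itemize}
\item $\partial_t\alpha$ and $\W$ vanish outside a fixed compact subset of $B$, and $\int_B\alpha$ is constant;
\item outside each neighbourhood of $y_*$, the functions $\alpha$, $1/\alpha$, $\partial_t\alpha$, $\W$ are bounded in $C^2_y$ uniformly in time;
\item for $(t,y)$ near $(0,y_*)$, $t<0$, the equation $\partial_t\alpha+\nabla\cdot(\alpha(\W+v^0))=0$ holds for a smooth field $v^0$ that is bounded in $C^{1,\mu}_y$.
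\end{itemize}
Then there is a smooth field $v$ on $[t_0,0)\times\R^n$, supported in $\overline B$, bounded in $C^{1,\mu}_y$ and equal to $v^0$ near $(0,y_*)$, such that $\partial_t\alpha+\nabla\cdot(\alpha(\W+v))=0$ on $[t_0,0)\times B$.
\end{lemma}

\begin{proof}
We use Bogovski\u{\i}'s operator \cite[Section III.3]{Galdi}. On a bounded Lipschitz domain $\Omega$, this is a linear right inverse $\mathcal B_\Omega$ of the divergence on functions of mean zero. It is bounded from $W_0^{m,p}(\Omega)$ to $W_0^{m+1,p}(\Omega)$ for all $m\ge0$ and $1<p<\infty$.

Let $R^0=\partial_t\alpha+\nabla\cdot(\alpha\W)$, and let $\chi$ be a cut-off function with small support that equals $1$ near $y_*$. For $t$ close to $0$,
\[
R:=R^0+\nabla\cdot(\alpha\chi v^0)=(1-\chi)R^0+\alpha\nabla\chi\cdot v^0
\]
has mean zero, is bounded in $C^1_y$, and has compact support in a fixed annulus $\Omega\subset B$ whose closure omits $y_*$. The field $\chi v^0-\alpha^{-1}\mathcal B_\Omega R$ solves the equation. It is bounded in $C^{1,\mu}_y$ because $W^{2,p}\subset C^{1,\mu}$ for large $p$. For $t$ away from $0$ we use $-\alpha^{-1}\mathcal B_BR^0$. The equation is affine in $v$, so the two fields can be joined by a partition of unity in time.
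\end{proof}

\subsection{The partial Legendre transform}

Write $\zeta=(\xi,z)$. Let $U(\zeta)$ be $C^1$ and piecewise smooth on $\R^2$, with $U_{\xi\xi}$ bounded below by a positive constant. Its \emph{partial Legendre transform} is
\[
\phi(y)=\sup_{\xi\in\R}\big(\xi y_1-U(\xi,y_2)\big).
\]
The map $\zeta\mapsto y=(U_\xi(\zeta),z)$ is a homeomorphism of the plane. The function $\phi$ is $C^1$, with $\nabla\phi=(\xi,-U_z)$, and wherever $U$ is smooth
\begin{equation}\label{eq:PLT}
\phi_{11}=\frac1{U_{\xi\xi}},\qquad \phi_{12}=-\frac{U_{\xi z}}{U_{\xi\xi}},\qquad \det D^2\phi=-\frac{U_{zz}}{U_{\xi\xi}} .
\end{equation}
So if the density is prescribed as a function of $\zeta$, the Monge--Amp\`ere equation becomes the linear equation
\begin{equation}\label{eq:linear}
\rho\,U_{\xi\xi}+U_{zz}=0 .
\end{equation}

\section{The two-phase problem}\label{sec:twophase}

In this section we solve \eqref{eq:linear} for a density that equals $1$ to the right of a curve and $K>1$ to its left. The main result is Theorem \ref{thm:profile}. We begin with the corner $\xi=|z|$.

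\begin{lemma}[The corner solution]\label{lem:corner}
There exist $K>1$ and $U_\infty\in C^1(\R^2)$, homogeneous of degree $\lambda+1$, with the following properties. Away from the origin, $U_\infty$ is smooth on each of the closed sectors $\{\xi\ge|z|\}$ and $\{\xi\le|z|\}$. It solves \eqref{eq:linear} there with $\rho=1$ and $\rho=K$ respectively, and $\partial_\xi^2U_\infty\simeq|\zeta|^{\lambda-1}$. As $\lambda\to1$, we have $K\to1$ and $U_\infty\to(\xi^2-z^2)/2$ in $C^1_{\mathrm{loc}}(\R^2)\cap W^{2,\infty}_{\mathrm{loc}}(\R^2\setminus\{0\})$.
\end{lemma}

\begin{proof}
On $(\pi/2,\pi/\lambda)$ the function $\vartheta\mapsto\tan\vartheta\tan\lambda\vartheta$ decreases from $+\infty$ to $0$. Let $\vartheta$ be the unique point of this interval where
\begin{equation}\label{eq:angle}
\tan\vartheta\,\tan\lambda\vartheta=\tan(\lambda\pi/4).
\end{equation}
The right-hand side exceeds $1$, so $\vartheta<3\pi/4$ and $K:=\tan^2\vartheta>1$. Using the principal branch, define
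\[
U_\infty=\begin{cases}\frac12\operatorname{Re}\,(\xi+iz)^{\lambda+1}&\text{if }\xi\ge|z|,\\[2pt]
A\operatorname{Re}\,(-\xi/\sqrt K+iz)^{\lambda+1}&\text{if }\xi\le|z|,\end{cases}
\qquad A=\frac{2^{\lambda/2}\sin(\lambda\pi/4)}{2(1+1/K)^{\lambda/2}\sin\lambda\vartheta}>0 .
\]
This function is even in $z$ and solves \eqref{eq:linear} in each sector. On the ray $\xi=z>0$ the two complex variables have arguments $\pi/4$ and $\vartheta$. The $z$-derivatives agree there by the choice of $A$. The ratio $-\partial_zU_\infty/\partial_\xi U_\infty$ equals $\tan(\lambda\pi/4)$ from the right and $-\sqrt K\tan\lambda\vartheta$ from the left, and these agree by \eqref{eq:angle}. Hence the gradients agree, and so do the values, by homogeneity.

Since $(\lambda-1)\vartheta<(\lambda-1)\pi/\lambda<\pi/2$, the $(\lambda-1)$-th power of each complex variable has positive real part on its closed sector. This gives the bound on $\partial_\xi^2U_\infty$. Finally, as $\lambda\to1$ we have $\vartheta\to3\pi/4$, $K\to1$ and $A\to1/2$.
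\end{proof}

Next we round off the corner. The slope $\mathrm d\xi/\mathrm dz$ of the interface will determine the rate at which it is stretched, so we need unbounded slopes. We obtain them within a compact family of smooth curves, by letting the tangent at one point become parallel to the $\xi$-axis.

\begin{defn}[Rounded corners]
For $\eps\in[0,1]$, let $G_\eps$ be the inverse of the function $\xi\mapsto-\eps\xi-\xi^3$. Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-1/2,1/2]$, and define
\[
\Gamma_\eps(z)=\chi(z)G_\eps(z)+(1-\chi(z))|z| .
\]
Let $\Sigma_\eps=\{\xi=\Gamma_\eps(z)\}$ and $\Omega_\eps^\pm=\{\pm(\xi-\Gamma_\eps(z))>0\}$. Let $\rho_\eps=1$ on $\Omega_\eps^+$ and $\rho_\eps=K$ on $\Omega_\eps^-$.
\end{defn}

Near the origin $\Sigma_\eps$ is the graph $z=-\eps\xi-\xi^3$. So the $\Sigma_\eps$ form a smooth family of smooth embedded curves, up to and including $\eps=0$, and they coincide with the corner outside $[-1,1]^2$. By isotopy extension there is a smooth family of diffeomorphisms $\Theta_\eps$ of the plane, equal to the identity outside $B_2$, such that $\Theta_\eps(\Omega_0^\pm)=\Omega_\eps^\pm$. Since $G_\eps'=-1/(\eps+3G_\eps^2)$, for $\eps>0$ we have
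\begin{equation}\label{eq:Gamma}
\Gamma_\eps(0)=0,\qquad |\Gamma_\eps(z)|\le\max\{1,|z|\},\qquad -\eps^{-1}-C\le\Gamma_\eps'\le C .
\end{equation}
Moreover, on $|z|\le1$ each derivative of $\Gamma_\eps(z)$ in $(\eps,z)$ is bounded by a constant times a power of $1/\eps$.

\begin{thm}[Solutions for rounded corners]\label{thm:profile}
For $\eps\in[0,1]$ there exist functions $U_\eps\in C^1(\R^2)$ that solve \eqref{eq:linear} in $\Omega_\eps^\pm$ with $\rho=\rho_\eps$, and have the following properties, uniformly in $\eps$.
\begin{enumerate}[(i)]
\item On each side of $\Sigma_\eps$, $U_\eps(\zeta)$ is smooth in $(\eps,\zeta)$ up to the boundary.
\item On each side, $|\partial_\eps^i\nabla^j(U_\eps-U_\infty)|\le C_{ij}|\zeta|^{1-j}\log|\zeta|$ for $|\zeta|\ge6$ and all $i,j\ge0$.
\item $\partial_\xi^2U_\eps\simeq(1+|\zeta|)^{\lambda-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: construction.} Let $\mathsf A_\eps=\operatorname{diag}(\rho_\eps,1)$ and $\nabla^\perp=(-\partial_z,\partial_\xi)$. A pair of locally Lipschitz functions $(u,u^\dagger)$ is the gradient of a solution of \eqref{eq:linear} if and only if
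\begin{equation}\label{eq:CR}
\mathsf A_\eps\nabla u=\nabla^\perp u^\dagger .
\end{equation}
Let $(\bar u,\bar u^\dagger)$ be the product of $\nabla U_\infty$ with a smooth function that vanishes on $B_2$ and equals $1$ outside $B_3$. Then $F=\mathsf A_\eps\nabla\bar u-\nabla^\perp\bar u^\dagger$ is piecewise smooth, supported in $\overline{B_3}\setminus B_2$, and independent of $\eps$. By the Lax--Milgram theorem there is a unique $\psi_\eps$ in the Hilbert space
\[
\mathcal H=\Big\{\psi\in H^1_{\mathrm{loc}}(\R^2):\ \nabla\psi\in L^2,\ \int_{B_4\setminus B_3}\psi=0\Big\}
\]
such that $\int(\mathsf A_\eps\nabla\psi_\eps+F)\cdot\nabla\psi=0$ for all $\psi\in\mathcal H$.

After pulling back by $\Theta_\eps$, this is a transmission problem across the fixed smooth curve $\Sigma_0$, with coefficients that are smooth in $(\eps,\zeta)$ on each side. Hence $\eps\mapsto\psi_\eps\circ\Theta_\eps$ is a smooth map into $\mathcal H$. Each of its $\eps$-derivatives solves a problem of the same type, with data given by the lower derivatives. Weak solutions of such problems satisfy local Sobolev estimates of every order on each side, up to the interface \cite[Theorem 4.20]{McLean}. Therefore $\psi_\eps$ is continuous, and smooth in $(\eps,\zeta)$ on each side.

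Outside $B_3$, the function $\partial_\eps^i\psi_\eps$ has bounded Dirichlet integral and solves the homogeneous problem across two rays. That problem is invariant under dilations. The local estimates on dyadic annuli therefore give
\begin{equation}\label{eq:decay}
|\partial_\eps^i\nabla^j\psi_\eps|\le C_{ij}|\zeta|^{-j}\qquad\text{for }|\zeta|\ge6,\ j\ge1 .
\end{equation}

Let $u=\bar u+\psi_\eps$. The field $\mathsf A_\eps\nabla u$ is divergence-free, so \eqref{eq:CR} has a solution $u^\dagger$, and $(u,u^\dagger)=\nabla U_\eps$ for some $U_\eps$. Fix the constants of integration by requiring that $u^\dagger=\partial_zU_\infty$ and $U_\eps=U_\infty$ at $(6,0)$. Then (i) holds. Outside $B_3$ and on each side, the entries of $D^2(U_\eps-U_\infty)$ are constant multiples of those of $\nabla\psi_\eps$. So (ii) follows from \eqref{eq:decay}, directly for $j\ge2$ and by integration for $j\le1$.

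\emph{Step 2: positivity away from the interface.} We drop the subscript $\eps$. For $a\in\R$ define
\[
\mathsf F_a=(U_\xi-az,\ -U_z+a\xi):\R^2\to\R^2 .
\]
This map is locally Lipschitz, and by \eqref{eq:linear}
\[
D\mathsf F_a=\begin{pmatrix}U_{\xi\xi}&U_{\xi z}-a\\-(U_{\xi z}-a)&\rho\,U_{\xi\xi}\end{pmatrix}.
\]
Thus $|D\mathsf F_a|^2\le C\det D\mathsf F_a$, that is, $\mathsf F_a$ is quasiregular. By homogeneity and \eqref{eq:linear},
\[
\xi\,\partial_\xi U_\infty-z\,\partial_zU_\infty=\lambda^{-1}(\xi^2+\rho z^2)\,\partial_\xi^2U_\infty\simeq|\zeta|^{\lambda+1},
\]
where $\rho$ is the density of the corner. By (ii), for any fixed $\zeta'\in\R^2$ we get $\zeta\cdot(\mathsf F_a(\zeta)-\zeta')>0$ on all large circles. So $\mathsf F_a$ has degree one at every value. A nonconstant quasiregular map is a holomorphic function composed with an orientation-preserving homeomorphism \cite[Section 5.5]{AIM}, so every preimage contributes at least one to the degree. Hence $\mathsf F_a$ is injective.

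In each of $\Omega^\pm$, the function $\sqrt\rho\,\mathsf F_a^1+i\,\mathsf F_a^2$ is holomorphic in $\xi/\sqrt\rho+iz$. It is injective, so its derivative does not vanish. Choosing $a=U_{\xi z}(\zeta_0)$ shows that $U_{\xi\xi}(\zeta_0)\ne0$ for every $\zeta_0\notin\Sigma$. The sets $\Omega^\pm$ are connected and $U_{\xi\xi}>0$ for large $|\zeta|$ by (ii). Therefore $U_{\xi\xi}>0$ in $\Omega^\pm$.

\emph{Step 3: positivity on the interface.} Let $U^\pm$ be smooth extensions of $U|_{\Omega^\pm}$ near a point $\zeta_0\in\Sigma$. Let $r$ be the signed distance to $\Sigma$, positive in $\Omega^+$, and let $n=(n^1,n^2)=\nabla r$. Since $U$ is $C^1$, we can write $U^+-U^-=\frac12r^2a$ with $a$ smooth. On $\Sigma$ this gives $D^2U^+-D^2U^-=a\,n\otimes n$. We take the trace and use $\Delta U^+=0$ and $\Delta U^-=(1-K)U^-_{\xi\xi}$ to find
\begin{equation}\label{eq:jump}
a=(K-1)U^-_{\xi\xi},\qquad U^+_{\xi\xi}=\big(1+(K-1)(n^1)^2\big)U^-_{\xi\xi}\qquad\text{on }\Sigma .
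\end{equation}
Suppose that one of $U^\pm_{\xi\xi}(\zeta_0)$ vanishes. Then both do. Since $a\ge0$ on $\Sigma$, both $a$ and its tangential derivative vanish at $\zeta_0$. So $D^3(U^+-U^-)(\zeta_0)$ is a multiple of $n\otimes n\otimes n$. The computation that gave \eqref{eq:jump} then applies at $\zeta_0$ to the derivatives of $U^\pm$ in the fixed direction $n=n(\zeta_0)$, and yields
\[
\partial_nU^+_{\xi\xi}(\zeta_0)=\big(1+(K-1)(n^1)^2\big)\,\partial_nU^-_{\xi\xi}(\zeta_0).
\]
But $U^\pm_{\xi\xi}$ are positive solutions of \eqref{eq:linear} in $\Omega^\pm$, so Hopf's lemma gives $\partial_nU^+_{\xi\xi}(\zeta_0)>0>\partial_nU^-_{\xi\xi}(\zeta_0)$. This is a contradiction.

Now (iii) follows from (ii) for large $|\zeta|$, and from compactness in $(\eps,\zeta)$ on bounded sets.
\end{proof}

We let the rounded part shrink in time. For $t\in[-1,0)$ define
\begin{equation}\label{eq:Ub}
U(t,\zeta)=H^{\lambda+1}U_{\eps(t)}(\zeta/H),\qquad b(t,z)=H\,\Gamma_{\eps(t)}(z/H),\qquad h(t,z)=U_\xi(t,b(t,z),z).
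\end{equation}
Let $\phi^\sharp(t,\cdot)$ be the partial Legendre transform of $U(t,\cdot)$. Let $\phi^+$ and $\phi^-$ be its restrictions to $\{y_1\ge h(t,y_2)\}$ and $\{y_1\le h(t,y_2)\}$.

\begin{cor}[The sharp interface]\label{cor:sharp}
We have $b\in L^1$, $h\in L^\lambda$, $|h|\le Cd_0^\lambda$ and $\phi^\pm\in S^{\lambda+1}$. The function $\phi^\sharp$ is $C^1$, and
\[
\det D^2\phi^+=1,\qquad\det D^2\phi^-=K,\qquad\phi^\pm_{11}\simeq d^{1-\lambda},\qquad\phi^\sharp_1(t,h,y_2)=b .
\]
\end{cor}

\begin{proof}
Let $\hat d=H+|\zeta|$. Say that $a(t,\zeta)$ has order $m$ if $\partial_t^i\nabla^ja\lessapprox\hat d^{\,m-j}$ on each side of the interface. We claim that $U$ has order $\lambda+1$. Each time derivative in \eqref{eq:Ub} costs a power of $s$, and $s^N\le C_{N,\eta}H^{-\eta}$. This proves the claim for $|\zeta|\le6H$. For $|\zeta|\ge6H$, Theorem \ref{thm:profile}(ii) gives
\begin{equation}\label{eq:far}
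|\partial_t^i\nabla^j(U-U_\infty)|\le Cs^{2i}|\zeta|^{\lambda+1-j}(H/|\zeta|)^\lambda\log(|\zeta|/H),
\end{equation}
and the claim follows by writing $H^{-\eta}=|\zeta|^{-\eta}(|\zeta|/H)^\eta$.

Similarly, $b\in L^1$, because $b=|z|$ for $|z|\ge H$ and $1/\eps(t)=Ms^2$. On the interface $\hat d\simeq d_0$, by \eqref{eq:Gamma}. The chain rule now gives $h\in L^\lambda$.

By Theorem \ref{thm:profile}, $|U_\xi|\le C\hat d^\lambda$ and $U_{\xi\xi}\simeq\hat d^{\lambda-1}$. The first bound gives $|h|\le Cd_0^\lambda$. The second gives $|U_\xi(t,\xi,z)-U_\xi(t,0,z)|\ge|\xi|^\lambda/C$. Together they show that $d\simeq\hat d$ when $y=(U_\xi,z)$. In the variables $(t,\zeta)$, the derivatives with respect to $y_1$, $y_2$ and $t$ at fixed $y$ are
\[
\frac1{U_{\xi\xi}}\partial_\xi,\qquad\partial_z-\frac{U_{\xi z}}{U_{\xi\xi}}\partial_\xi,\qquad\partial_t-\frac{U_{\xi t}}{U_{\xi\xi}}\partial_\xi .
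\]
They lower the order by $\lambda$, $1$ and $0$ respectively. Since $\phi^\sharp=\xi U_\xi-U$ has order $\lambda+1$, we get $\phi^\pm\in S^{\lambda+1}$. The other statements follow from \eqref{eq:PLT} and $\phi^\sharp_1=\xi$.
\end{proof}

\section{Smooth solutions near the singular point}\label{sec:local}

Near the origin we look for a force of the form
\begin{equation}\label{eq:localforce}
v^0=-Jy+(V,0).
\end{equation}
The total velocity is then $(\phi_2+V,-\phi_1)$. By Corollary \ref{cor:sharp}, a particle on the interface satisfies $\dot y_2=-b$. So the $y_1$-thickness of a thin, area-preserving layer along the interface should be proportional to the solution $w(t,z)$ of
\begin{equation}\label{eq:w}
w_t=(bw)_z,\qquad w(-1,\cdot)=1 .
\end{equation}
We begin by showing that this layer is much thinner than the local length scale $d_0^\lambda$.

\begin{lemma}[Thickness of the layer]\label{lem:w}
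The solution of \eqref{eq:w} is smooth and positive, $w\in L^M$, and $1/w\in L^{-M}$.
\end{lemma}

\begin{proof}
Fix $(t,z)$ with $z$ in a bounded set. Let $D=d_0(t,z)$ and $\sigma=\log(1/D)$, so that $\sigma\le s(t)$. Let $z(t')$, $t'\in[-1,t]$, be the solution of $\dot z=-b(t',z)$ with $z(t)=z$. Then
\[
\log w(t,z)=\int_{-1}^tb_z(t',z(t'))\dd t' .
\]
By \eqref{eq:Gamma}, we have $b(t',0)=0$, $b_z\le C$ and $|b|\le d_0$. Also $H$ is decreasing. So along the characteristic $\frac{\mathrm d}{\mathrm dt'}|z|\ge-C|z|$ and $\frac{\mathrm d}{\mathrm dt'}d_0\le d_0$. Hence
\begin{equation}\label{eq:char}
|z(t')|\le CD,\qquad d_0(t',z(t'))\ge D/e .
\end{equation}

\emph{Lower bound.} At times when $|z(t')|>H(t')$ we have $|b_z|=1$. At all other times $2H(t')\ge D/e$, so $s(t')\le\sigma+2$. Since $b_z\ge-1/\eps-C$ and $\mathrm dt'/\eps=M\dd s$, we obtain $w\ge D^M/C$.

\emph{Upper bound.} We always have $w\le C$. Let $\eta\in(0,1)$. At times when $s(t')\le(1-\eta)\sigma$, \eqref{eq:char} gives $|z(t')|/H(t')\le CD^\eta$, while $\eps(t')\ge1/(M\sigma^2)$. If $D$ is small, depending on $\eta$, it follows that $|z(t')|/H(t')\le\min\{\eps^2,1/2\}$. At such points $\Gamma_\eps=G_\eps$ and $|G_\eps|\le\eps$, so
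\[
b_z\le-\frac1{\eps+3\eps^2}\le-\frac1\eps+3 .
\]
Using $b_z\le C$ at the remaining times, we obtain $w\le C_\eta D^{(1-\eta)M}$.

\emph{Derivatives.} For $k\ge1$ the function $l^{(k)}=\partial_z^k\log w$ vanishes at $t=-1$ and satisfies
\[
(\partial_t-b\,\partial_z)\,l^{(k)}=k\,b_z\,l^{(k)}+\partial_z^{k+1}b+\sum_{j=1}^{k-1}\binom k{j-1}\,\partial_z^{k+1-j}b\;l^{(j)} .
\]
The coefficient $kb_z$ is bounded from above. We integrate along the characteristic and use $b\in L^1$ and \eqref{eq:char}. By induction, $l^{(k)}\lessapprox d_0^{-k}$. Time derivatives are then estimated from the equation $(\log w)_t=b(\log w)_z+b_z$. So $\log w\in L^0$, which together with the two bounds on $w$ proves the lemma.
\end{proof}

Next we smooth the potential across this layer. Fix a smooth convex function $p:\R\to\R$ such that
\[
p(\theta)=\theta^2/2\quad\text{for }\theta\le-1,\qquad p(\theta)=0\quad\text{for }\theta\ge0 .
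\]
(Choose $p''\ge0$ with the same integral and first moment on $[-1,0]$ as the constant $1$.) For small $\delta>0$ let
\[
\omega=\delta w,\qquad\theta=\frac{y_1-h}\omega,\qquad Y(t,\theta,y_2)=h+\omega\theta .
\]
The \emph{layer} is the set $\{-1\le\theta\le0\}$, and the regions beside it are $\Rg^+=\{\theta\ge0\}$ and $\Rg^-=\{\theta\le-1\}$. From now on we work in a fixed large box that contains $B_2$ and the part of the layer with $|y_2|\le2$, and we assume that $|y_2|\le2$. Since $M>\lambda$, we have $\omega\le d_0^\lambda$ for small $\delta$, so $d\simeq d_0$ in the layer.

In the layer we use $(t,\theta,y_2)$ as coordinates, and write $\pf_t$ and $\pf_2$ for derivatives at fixed $\theta$. The Cartesian derivatives are
\begin{equation}\label{eq:cartesian}
\partial_1=\omega^{-1}\partial_\theta,\qquad\partial_2=\pf_2-\omega^{-1}Y_2\,\partial_\theta,\qquad\partial_t=\pf_t-\omega^{-1}Y_t\,\partial_\theta .
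\end{equation}
For fixed $\delta$ they map $L^m$ into $L^{m-\lambda-\nu}$, $L^{m-1-\nu}$ and $L^{m-\nu}$ respectively. In particular, each of them maps $L^m$ into $L^{m-M}$.

\begin{defn}[The smooth potential]
Extend $\phi^+$ to a function of class $S^{\lambda+1}$ on the whole plane by Lemma \ref{lem:extension}. The difference $\phi^--\phi^+$ and its gradient vanish on the interface, so
\[
\phi^--\phi^+=\tfrac12\,q\,(y_1-h)^2\qquad\text{on }\{y_1\le h\},
\]
with $q$ smooth. Define $\phi=\phi^+$ on $\Rg^+$ and $\phi=\phi^++\omega^2q\,p(\theta)$ on $\{\theta\le0\}$. Let $\rho=\det D^2\phi$.
\end{defn}

The function $\phi$ is smooth for $t<0$, because $p$ vanishes to infinite order at $0$. It equals $\phi^\pm$ on $\Rg^\pm$. So $\rho=1$ on $\Rg^+$ and $\rho=K$ on $\Rg^-$. In the next lemma, $\delta L^m$ denotes $\delta$ times a function that satisfies the bounds of $L^m$ uniformly in $\delta$.

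\begin{lemma}[The density in the layer]\label{lem:layer}
In the layer,
\begin{equation}\label{eq:layer}
\phi_1=b+\delta L^{1+\nu},\qquad\rho=1+(K-1)p''(\theta)+\delta L^\nu .
\end{equation}
If $\delta$ is small and fixed, then $1/2\le\rho\le C$ and $D^2\phi$ is positive definite. All derivatives of $\phi$ are bounded outside each neighbourhood of $(t,y)=(0,0)$. Moreover, in the layer,
\begin{equation}\label{eq:second}
\partial_t^i\partial_1^j\partial_2^k\phi\in L^{\lambda+1-\lambda j-k}\qquad\text{for }i+j+k\le2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $a|_h$ for the value of $a$ at $(t,h,y_2)$. If $a\in S^m$ on $\{y_1\le h\}$, then $a|_h\in L^m$, and the fundamental theorem of calculus gives
\begin{equation}\label{eq:taylor}
a(t,h+r\omega\theta,y_2)=a|_h+\delta L^{m+\nu}\qquad\text{uniformly for }r\in[0,1].
\end{equation}
By Taylor's formula, $q=2\int_0^1(1-r)(\phi^-_{11}-\phi^+_{11})(t,h+r\omega\theta,y_2)\dd r$. Hence $q|_h\in L^{1-\lambda}$ and $q=q|_h+\delta L^{1-\lambda+\nu}$. Thus
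\[
\omega^2q\,p(\theta)\in\delta^2L^{\lambda+1+2\nu}.
\]
With \eqref{eq:cartesian} and \eqref{eq:taylor}, this proves \eqref{eq:second} and the formula for $\phi_1$.

Let $n=(1,-h_2)$, so that $D^2\phi^-|_h-D^2\phi^+|_h=q|_h\,n\otimes n$. By \eqref{eq:cartesian},
\[
\omega\partial_1=\partial_\theta,\qquad\omega\partial_2=-h_2\,\partial_\theta+\big(\omega\pf_2-\theta\omega_2\,\partial_\theta\big).
\]
The operator $h_2\partial_\theta$ maps $L^m$ into $L^{m+\lambda-1}$, while the operator in brackets maps $L^m$ into $\delta L^{m+\lambda-1+\nu}$. Therefore the leading part of $D^2(\omega^2q\,p)$ is $q|_h\,p''\,n\otimes n$. More precisely,
\begin{equation}\label{eq:hessian}
D^2\phi=(1-p'')\,D^2\phi^+|_h+p''\,D^2\phi^-|_h+\delta\begin{pmatrix}L^{1-\lambda+\nu}&L^\nu\\L^\nu&L^{\lambda-1+\nu}\end{pmatrix}.
\end{equation}
The entries of $D^2\phi^\pm|_h$ have orders $1-\lambda$, $0$ and $\lambda-1$. So the last matrix changes the determinant by a term in $\delta L^\nu$. The two matrices $D^2\phi^\pm|_h$ differ by a matrix of rank one, so the determinant is affine on the line through them. This proves the formula for $\rho$.

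Since $p''\ge0$, we have $\rho\ge1/2$ for small $\delta$. The matrix $D^2\phi$ is then never singular, and it is positive definite on $\Rg^+$. By connectedness it is positive definite everywhere. Finally, where $d$ is bounded below, all derivatives are bounded by the symbol estimates and \eqref{eq:cartesian}.
\end{proof}

We now fix such a $\delta$ and estimate the force. With the compressible system in mind, we allow the density to be multiplied by a factor $1+\mathsf e$. For Theorem \ref{thm:torus} only case (a) below is needed.

\begin{prop}[Regularity of the force]\label{prop:force}
Let $\tilde\rho=\rho\,(1+\mathsf e)$, where one of the following holds:
\begin{enumerate}[(a)]
\item $\mathsf e=0$;
\item $\lambda(\lambda-1)\le1$, and $\mathsf e$ is a smooth function of $(t,y_1,y_2)$ and of a parameter $y_3$ in a compact interval, with $|\mathsf e|\le1/2$. The function $\mathsf e$ and each of its $y_3$-derivatives belong to $S^{\lambda+1}$ on $\Rg^\pm$ and to $L^{\lambda+1}$ in the layer, uniformly in $y_3$.
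\end{enumerate}
Then there is a function $V$, smooth for $t<0$, such that
\begin{equation}\label{eq:cont}
\partial_t\tilde\rho+\partial_1\big(\tilde\rho\,(\phi_2+V)\big)-\partial_2\big(\tilde\rho\,\phi_1\big)=0,
\end{equation}
and whose $C^{1,\mu}$ norm, taken in all variables together over $t\in[-1,0)$ and the box, is finite.
\end{prop}

\begin{proof}
Equation \eqref{eq:cont} prescribes $\partial_1(\tilde\rho V)$. We define $V$ by integrating in $y_1$ from the interface, where we take the value
\[
V^0=h_t-\partial_2\big[\phi(t,h(t,y_2),y_2)\big]\in L^\lambda .
\]
Then $V$ is smooth for $t<0$. In this proof $\nabla$ denotes the Cartesian gradient in all variables.

We will use Lemma \ref{lem:holder} in the following form. Suppose that $\nabla a\lessapprox d^{\,m}$ and $\nabla^2a\lessapprox d^{\,m-m'}$, where $m>\mu m'>0$. Then $\nabla a$ is $\mu$-H\"older, with a uniform constant, along every segment on which these bounds hold. The same is true with $d_0$ in place of $d$. For example, a function in $L^\lambda$ that does not depend on $y_1$ is of class $C^{1,\mu}$, since we can take $m=\lambda-1$ and $m'=1$. This applies to $V^0$.

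\emph{Step 1: the layer.} In the coordinates $(t,\theta,y_2)$, equation \eqref{eq:cont} reads
\begin{equation}\label{eq:contlayer}
\pf_t(\omega\tilde\rho)-\pf_2(\omega\tilde\rho\,\phi_1)+\partial_\theta(\tilde\rho P)=0,\qquad P=V-Y_t+\pf_2\phi ,
\end{equation}
and $P=0$ at $\theta=0$. By \eqref{eq:exponents}, the inequality $\lambda(\lambda-1)\le1$ is equivalent to $\nu\le\lambda+1$. So in both cases Lemma \ref{lem:layer} gives
\[
\tilde\rho=1+(K-1)p''(\theta)+L^\nu,\qquad\phi_1=b+L^{1+\nu}.
\]
Substitute these expressions in the first two terms of \eqref{eq:contlayer}. The leading part is
\[
\big(1+(K-1)p''(\theta)\big)\big(\omega_t-(b\omega)_2\big),
\]
which vanishes by \eqref{eq:w}, and the remainder lies in $L^{M+\nu}$. Hence $P\in L^{M+\nu}$. For the same reason,
\[
\partial_\theta\big(Y_t-\pf_2\phi\big)=\omega_t-\pf_2(\omega\phi_1)\in L^{M+\nu}.
\]
Integrating from $\theta=0$, we obtain
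\begin{equation}\label{eq:Vlayer}
V-V^0\in L^{M+\nu}.
\end{equation}
By \eqref{eq:cartesian}, $\nabla(V-V^0)\lessapprox d_0^\nu$ and $\nabla^2(V-V^0)\lessapprox d_0^{\nu-M}$. Since $\nu=(\lambda-1)M>\mu M$, the gradient $\nabla V$ is bounded in the layer and uniformly $\mu$-H\"older along segments contained in it.

\emph{Step 2: the two sides.} We show that on each of $\Rg^\pm$ the function $V$ agrees with a $C^{1,\mu}$ function defined on the whole box. On these regions,
\[
\partial_1(\tilde\rho V)=-R,\qquad R=\tilde\rho_t+\phi_2\tilde\rho_1-\phi_1\tilde\rho_2 .
\]
By Step 1, the values of $\tilde\rho V$ on the two edges of the layer belong to $L^\lambda$, hence to $C^{1,\mu}$. In case (a), $\tilde\rho$ is constant and $R=0$, and the claim follows.

In case (b), both $R$ and $\mathsf e'=(1+\mathsf e)^{-1}-1$ belong to $S^{\lambda+1}$. Extend them from the region under consideration by Lemma \ref{lem:extension}. Every $a\in S^{\lambda+1}$ satisfies $\nabla a\lessapprox d$ and $\nabla^2a\lessapprox d^{1-\lambda}$. Since $\mu\lambda<1$, we get $\mathsf e'\in C^{1,\mu}$. The first derivatives of $R$ are bounded, and so are those second derivatives that do not involve $y_1$. Therefore $\mathcal I=\int_0^{y_1}R\dd y_1'$ has bounded derivatives up to order two. On the region,
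\[
V=\rho^{-1}(1+\mathsf e')\big((\tilde\rho V+\mathcal I)|_{\mathrm{edge}}-\mathcal I\big),
\]
where $\rho$ is constant and the edge is the graph of a $C^{1,\mu}$ function. This proves the claim.

\emph{Step 3: gluing.} Take a segment between any two points. Follow it to its first point in $\Rg^+\cup\Rg^-$, and jump to its last point in the same one of these two closed sets. Then continue to its next point in the other set, and jump to its last point in that set. (Omit any step for which there is no such point.) This divides the segment into at most five pieces. Each piece either lies in the layer, or has both endpoints in $\Rg^+$, or has both endpoints in $\Rg^-$. Steps 1 and 2 now show that $\nabla V$ is $\mu$-H\"older.
\end{proof}

\begin{rmk}[Divergence of the force]\label{rmk:div}
In case (a), the field \eqref{eq:localforce} is the sum of a rigid rotation, the shear flow $(V^0(t,y_2),0)$ and a remainder. Its divergence $V_1$ vanishes outside the layer. Inside the layer it belongs to $L^\nu$ by \eqref{eq:Vlayer}, so it tends to zero at the singular point like a power of the distance.
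\end{rmk}

\section{Blow-up on the torus}\label{sec:torus}

In this section we prove Theorem \ref{thm:torus}. First we join $\phi$ to the state of rest, in space and in time.

\begin{lemma}[A global potential]\label{lem:global}
Let $\tau>0$. There exist $R_0>0$ and a smooth function $\bar\phi$ on $(-\infty,0)\times\R^2$ with the following properties:
\begin{itemize}
\item $\bar\phi=|y|^2/2$ if $t\le-\tau$ or $|y|\ge R_0$, and $\bar\phi-\phi$ is constant near $(t,y)=(0,0)$;
\item $D^2\bar\phi$ is positive definite, and $\bar\rho=\det D^2\bar\phi$ lies between two positive constants;
\item all derivatives of $\bar\phi-|y|^2/2$ are bounded outside each neighbourhood of $(0,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\phi$ is bounded on $[-1,0)\times B_1$. Choose a smooth radial function $\Pi$ with positive definite Hessian such that $\Pi\le\phi-1$ on $B_{1/4}$, $\Pi\ge\phi+1$ on $B_1\setminus B_{3/4}$, and $\Pi=|y|^2/2+C_0$ for $|y|\ge R_0$. This is possible if $R_0$ is large. Let $\mathsf m$ be a smooth convex function with $\mathsf m(r)=0$ for $r\le-1$ and $\mathsf m(r)=r$ for $r\ge1$. Define $\hat\phi=\Pi+\mathsf m(\phi-\Pi)$ on $B_1$ and $\hat\phi=\Pi$ elsewhere. Then $\hat\phi$ is smooth, it equals $\phi$ on $B_{1/4}$, and
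\[
D^2\hat\phi\ge\mathsf m'\,D^2\phi+(1-\mathsf m')\,D^2\Pi\qquad\text{on }B_1 .
\]
Let $\chi(t)\in[0,1]$ be smooth, equal to $0$ for $t\le-\frac12\min\{\tau,1\}$ and equal to $1$ near $t=0$. By Lemma \ref{lem:layer}, the function $\bar\phi=\chi(\hat\phi-C_0)+(1-\chi)|y|^2/2$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Choose $\lambda\in(1+\mu,2)$, and let $B=B_{R_0+1}$. The map $\nabla\bar\phi$ is a diffeomorphism of $B$, so $\int_B\bar\rho=|B|$ at all times. By Proposition \ref{prop:force}(a), Lemma \ref{lem:completion} applies to $\bar\rho$, the wind $J(y-\nabla\bar\phi)$ and the local force \eqref{eq:localforce}. We obtain a solution of \eqref{eq:SG} on $[-\tau,0)\times\R^2$ that is at rest initially and outside $B$, with a force that is bounded in $C^{1,\mu}$.

The equations are invariant under the scaling
\begin{equation}\label{eq:scaling}
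(\rho,\phi,v)\mapsto\big(\rho(t,y/\varsigma),\ \varsigma^2\phi(t,y/\varsigma),\ \varsigma v(t,y/\varsigma)\big).
\end{equation}
We take $\varsigma(R_0+1)<1/2$, extend the deviation from rest periodically, and shift time by $\tau$. This gives a solution on $\T^2$ that satisfies (i).

We check (ii) and (iii) before rescaling. At the point $(h(t,0),0)$ we have $\phi_{11}\simeq H^{1-\lambda}=e^{(\lambda-1)/|t|}$ by Corollary \ref{cor:sharp}. Since $\lambda-1>\mu$, this proves (ii). The convergence in (iii) follows from the bounds on the derivatives of $\bar\phi$. Both $h(t,0)$ and $\omega(t,0)$ tend to $0$. So near the origin the limit of $\rho$ equals $1$ on the positive $y_1$-axis and $K$ on the negative $y_1$-axis. This proves (iii), and (iv) is Lemma \ref{lem:unique}.

It remains to prove the last statement, for which we glue in a different way. By \eqref{eq:far} and Lemma \ref{lem:corner}, $U(t,\cdot)$ tends to $(\xi^2-z^2)/2$ in $C^1_{\mathrm{loc}}(\R^2)\cap W^{2,\infty}_{\mathrm{loc}}(\R^2\setminus\{0\})$ as first $t\to0$ and then $\lambda\to1$. By \eqref{eq:PLT}, $\phi^\sharp$ tends to $|y|^2/2$ in the same sense. Also $\phi-\phi^\sharp=O(\delta)$ in $C^1$, and $D^2\phi$ is given in the layer by \eqref{eq:hessian}. So we can make
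\[
\sup_{t_0\le t<0}\big\|\phi(t)-|y|^2/2\big\|_{C^2(B_1\setminus B_{1/2})}+\sup|\rho-1|
\]
as small as we wish by choosing first $\lambda$ close to $1$, and then $\delta$ and $t_0\in(-\tau,0)$ close to $0$. Here we used \eqref{eq:layer} for the second term. Let $\chi\in C_c^\infty(B_1)$ be a fixed function that equals $1$ on $B_{1/2}$. For $t\in[t_0,0)$, the potential $|y|^2/2+\chi\,(\phi-|y|^2/2)$ is then convex, and its Hessian determinant is within $\min\{\eps_0,1/2\}$ of $1$. Let $\mu_0=\lambda-1$. For $\mu<\mu_0$, Lemma \ref{lem:completion} and \eqref{eq:scaling} give a solution on $[t_0,0)\times\T^2$ as before, which we again call $(\rho,\phi,v)$.

To start it from rest, replace $\rho$ by $1+\tilde\chi(t)(\rho-1)$, where $\tilde\chi\in[0,1]$ is smooth, vanishes for $t\le3t_0/4$, and equals $1$ for $t\ge t_0/2$. The periodic Monge--Amp\`ere equation with a smooth positive density of mean one has a smooth solution, unique up to a constant \cite{Cordero}. It depends smoothly on $t$ by the implicit function theorem. The force $-\rho^{-1}\nabla\Delta^{-1}(\partial_t\rho+\nabla\cdot(\rho\W))$ makes this a solution of \eqref{eq:SG} on $[-\tau,t_0/4]$. We join this force to $v$ by a partition of unity on $[t_0/2,t_0/4]$.
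\end{proof}

\section{Blow-up for the compressible equations}\label{sec:compressible}

In this section we prove Theorem \ref{thm:compressible}. After a horizontal translation we may assume that $y_*=(0,0,y_3^*)$. Define
\[
N(r)=(f^*)'(-r),\qquad k(y_3)=g\,y_3\ln y_3-(g+\ell)\,y_3,\qquad\Phi^0(y)=\tfrac12|y_h|^2+k(y_3).
\]
The function $N$ is smooth, positive and strictly decreasing on $(-\infty,0)$. We have $k''=g/y_3$ and $N(k')=\sigma_\ell$, and $k'<0$ on $\overline B$. The following lemma describes states of the compressible system by convex potentials. It amounts to using a function of pressure as the vertical coordinate, as in \cite{HB}.

\begin{lemma}[Convex potentials for the compressible system]\label{lem:potential}
Let $\Phi\in C^\infty(\Y)$ have positive definite Hessian and equal $\Phi^0$ outside a compact subset of $B$. Suppose that
\[
\alpha[\Phi]:=N(\Phi_3)\,\frac{y_3}g\,\det D^2\Phi\;\mathbf 1_\X
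\]
has mass one. Then $T_{\alpha[\Phi]}$ is a diffeomorphism that equals the identity outside a compact subset of $B$, and $\W[\alpha[\Phi]]=J(y-\nabla\Phi)$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha[\Phi]$ and $\nabla_h=(\partial_1,\partial_2)$. Define
\[
\psi(y)=\frac{\frac12|y_h|^2-\Phi(y)}{y_3},\qquad\mathsf S(y)=\Big(\nabla_h\Phi,\ \frac1g\big(y\cdot\nabla\Phi-\Phi-\tfrac12|\nabla_h\Phi|^2\big)\Big).
\]
For $y,y'\in\Y$, a direct computation gives
\begin{equation}\label{eq:bregman}
c(\mathsf S(y),y')-\psi(y')=\Phi_3(y)+\frac{\Phi(y')-\Phi(y)-\nabla\Phi(y)\cdot(y'-y)}{y_3'} .
\end{equation}
So $y$ is the unique minimiser of $c(\mathsf S(y),\cdot)-\psi$, and in particular $\mathsf S$ is injective. Also $\det D\mathsf S=(y_3/g)\det D^2\Phi>0$, and $\mathsf S$ is the identity outside a compact subset of $B$. Hence $\mathsf S$ is a diffeomorphism of $B$ onto itself.

On $\X$ define $\varphi=\Phi_3\circ\mathsf S^{-1}$ and $\sigma=(f^*)'(-\varphi)$. By a change of variables, $\mathsf S^{-1}$ pushes $\sigma$ forward to $\alpha$, so $\sigma$ is a probability density. By \eqref{eq:bregman}, $\varphi(x)+\psi(y)\le c(x,y)$, with equality when $x=\mathsf S(y)$. Therefore $\mathsf S^{-1}$ is optimal. For any probability density $\sigma'$ on $\X$, the same inequality and the Fenchel--Young inequality give
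\[
E(\sigma',\alpha)\ge\int\psi\dd\alpha+\int_\X\big(\varphi\sigma'+f(\sigma')\big)\dd x\ge\int\psi\dd\alpha-\int_\X f^*(-\varphi)\dd x .
\]
Both are equalities for $\sigma'=\sigma$. So $\sigma=\sigma_*[\alpha]$ and $T_\alpha^{-1}=\mathsf S$. The formula for $\W$ follows because $J$ ignores the third component.
\end{proof}

The strategy is to place a copy of the planar solution in each horizontal plane, with a time delay that increases with the distance from $y_*$. The vertical derivatives of the potential then produce only the lower-order factor allowed in Proposition \ref{prop:force}(b).

\begin{proof}[Proof of Theorem \ref{thm:compressible}]
Let $\lambda=(1+\sqrt5)/2$, so that $\lambda(\lambda-1)=1$ and $\mu<\lambda-1$. We work on the time interval $[-\tau,0)$. Let $\bar\phi$ be given by Lemma \ref{lem:global}, let $r$ be the radius of $B$, and let $\beta(y_3)=16\tau(y_3-y_3^*)^2/r^2$. For small $\varsigma>0$ define
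\[
\widetilde\Phi(t,y)=\varsigma^2\,\bar\phi\big(t-\beta(y_3),\,y_h/\varsigma\big)+k(y_3).
\]
This equals $\Phi^0$ at $t=-\tau$, and also outside the cylinder $Z=\{|y_h|\le\varsigma R_0,\ |y_3-y_3^*|\le r/4\}$. We take $\varsigma R_0\le r/4$. Below, $\bar\phi$, $\bar\rho$ and their derivatives are evaluated at $(t-\beta,y_h/\varsigma)$.

\emph{Step 1: the density.} Let
\[
Q=\bar\phi_{tt}-\bar\rho^{-1}\big(\bar\phi_{22}\bar\phi_{1t}^2-2\bar\phi_{12}\bar\phi_{1t}\bar\phi_{2t}+\bar\phi_{11}\bar\phi_{2t}^2\big).
\]
By Corollary \ref{cor:sharp} and \eqref{eq:second}, near the singular point $Q$ and $\bar\phi_t$ belong to $S^{\lambda+1}$ on $\Rg^\pm$ and to $L^{\lambda+1}$ in the layer. In particular, they are bounded everywhere. The horizontal block of $D^2\widetilde\Phi$ is $D^2\bar\phi$, and its Schur complement is $k''+\varsigma^2(\beta'^2Q-\beta''\bar\phi_t)$. So $D^2\widetilde\Phi$ is positive definite for small $\varsigma$, and in $B$ we have
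\begin{equation}\label{eq:alpha}
\alpha[\widetilde\Phi]=\sigma_\ell\,\bar\rho\,(1+\mathsf e),\qquad1+\mathsf e=\frac{N(k'-\varsigma^2\beta'\bar\phi_t)}{N(k')}\Big(1+\frac{\varsigma^2y_3}g\big(\beta'^2Q-\beta''\bar\phi_t\big)\Big).
\end{equation}
Here $\mathsf e$ is a smooth function of $(y_3,\bar\phi_t,Q)$ that vanishes when $\bar\phi_t=Q=0$, and $\mathsf e=O(\varsigma^2)$. Near the singular point we may replace $\bar\phi$ by $\phi$ in these formulas, and the resulting function $\mathsf e$ satisfies the hypotheses of Proposition \ref{prop:force}(b). Let $V$ be given by that proposition. The factor $\sigma_\ell$ and the delay $\beta$ are constant on each horizontal plane. So, by \eqref{eq:cont} and \eqref{eq:scaling}, the horizontal field
\[
v^0=-Jy+\big(\varsigma V(t-\beta(y_3),y_h/\varsigma,y_3),\,0,\,0\big)
\]
satisfies
\begin{equation}\label{eq:local3D}
\partial_t\alpha[\widetilde\Phi]+\nabla\cdot\Big(\alpha[\widetilde\Phi]\,\big(J(y-\nabla\widetilde\Phi)+v^0\big)\Big)=0\qquad\text{near }(0,y_*).
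\end{equation}
It is bounded in $C^{1,\mu}_y$ because $V$ is of class $C^{1,\mu}$ in all of its variables together.

\emph{Step 2: the total mass.} Let $m(t)=\int_Z(\alpha[\widetilde\Phi]-\sigma_\ell)\dd y$. This function is smooth, $m(-\tau)=0$, and $|m|\le C\varsigma^2$. Its derivative is bounded. To see this, use \eqref{eq:local3D} and the divergence theorem on a small ball around $y_*$, and note that $\partial_t\alpha[\widetilde\Phi]$ is bounded outside that ball.

Fix a nonzero function $\chi\ge0$ in $C_c^\infty(B)$ that vanishes for $|y-y_*|\le r/2$. Let $\mathfrak m(a)=\int_B(\alpha[\Phi^0+a\chi]-\sigma_\ell)\dd y$. This is smooth near $a=0$, $\mathfrak m(0)=0$, and integration by parts gives
\[
\mathfrak m'(0)=\int\Big(N'(k')\chi_3+N(k')\Big(\chi_{11}+\chi_{22}+\frac{y_3}g\chi_{33}\Big)\Big)\dd y=\frac1g\int\chi\,\partial_3\sigma_\ell\dd y<0 .
\]
So for small $\varsigma$ the equation $\mathfrak m(a(t))=-m(t)$ defines a small smooth function $a(t)$, with $a(-\tau)=0$ and $a'$ bounded. Let $\Phi=\widetilde\Phi+a(t)\chi$ and $\alpha=\alpha[\Phi]$. The support of $\chi$ does not meet $Z$. Hence $D^2\Phi$ is positive definite and $\alpha$ has mass one. By Lemma \ref{lem:potential}, $\W[\alpha]=J(y-\nabla\Phi)$.

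\emph{Step 3: conclusion.} When $y$ stays away from $y_*$, the point $(t-\beta,y_h/\varsigma)$ stays away from $(0,0)$. So by Lemma \ref{lem:global}, \eqref{eq:local3D} and Step 2, all the hypotheses of Lemma \ref{lem:completion} hold. That lemma provides the force $v$. We have $\alpha(-\tau)=\overline\alpha$, and (i) follows from \eqref{eq:alpha} and Lemma \ref{lem:potential}.

On the plane $y_3=y_3^*$ the delay is zero. Near $y_*$ on this plane, the $y_1$-derivative of the second component of $\W[\alpha]$ is $1-\phi_{11}$. So (ii) follows as in the proof of Theorem \ref{thm:torus}. The convergence in (iii) holds because $\partial_t\alpha$ is bounded away from $y_*$. Finally, $\mathsf e$ tends to zero at the singular point. By \eqref{eq:alpha}, the limit of $\alpha$ has the one-sided limits $\sigma_\ell(y_*)$ and $K\sigma_\ell(y_*)$ along the line through $y_*$ in the $y_1$-direction. Shifting time by $\tau$ completes the proof.
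\end{proof}

\appendix

\section{Two calculus lemmas}\label{sec:app}

\begin{lemma}[Extension of symbols]\label{lem:extension}
Let $\tilde h(t,y_2)\in L^\lambda$ satisfy $|\tilde h|\le Cd_0^\lambda$. There is a linear operator that extends functions of class $S^m$ on $\{y_1\ge\tilde h\}$ to functions of class $S^m$ defined for all $y_1$. The same holds for $\{y_1\le\tilde h\}$.
\end{lemma}

\begin{proof}
Let $r=(y_1-\tilde h)/(H^2+y_2^2)^{\lambda/2}$. On $\{|r|\le1\}$ we have $d\simeq d_0$. By the chain rule, a function $a$ belongs to $S^m$ on a part of this set if and only if, in the coordinates $(t,r,y_2)$,
\begin{equation}\label{eq:rcoords}
\partial_t^i\partial_r^j\partial_2^ka\lessapprox d_0^{\,m-k}\qquad\text{for all }i,j,k\ge0 .
\end{equation}
Seeley \cite{Seeley} constructed numbers $c_l$ such that $\sum_l|c_l|2^{lj}<\infty$ and $\sum_lc_l(-2^l)^j=1$ for all $j\ge0$. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. For $r<0$ define
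\[
a(t,r,y_2)=\sum_{l\ge0}c_l\,\chi(2^lr)\,a(t,-2^lr,y_2).
\]
All derivatives match at $r=0$. The extension vanishes for $r\le-1$ and satisfies \eqref{eq:rcoords}.
\end{proof}

\begin{lemma}[A pointwise criterion for H\"older continuity]\label{lem:holder}
Let $G$ be a real $C^1$ function on an interval, and suppose that $|G|^{1-\mu}|G'|^\mu\le A$. Then $|G(r)-G(r')|\le C_\mu A\,|r-r'|^\mu$.
\end{lemma}

\begin{proof}
The function $\operatorname{sgn}(G)|G|^{1/\mu}$ is $C^1$, and its derivative is at most $A^{1/\mu}/\mu$ in absolute value. We recover $G$ by composing it with the $\mu$-H\"older function $r\mapsto\operatorname{sgn}(r)|r|^\mu$.
\end{proof}

\end{document}
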